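\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem*{ex*}{Example}

\begin{document}
\title{Open books and weak symplectic cobordisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Klukas and Avdek constructed an exact symplectic cobordism from two open books
with a common page to the open book with the composed monodromy. We show that,
if weak cobordisms are allowed, the monodromy at the positive end may also be
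multiplied by fragile symplectomorphisms, such as negative even powers of
four-dimensional Dehn twists. The only hypothesis is that the cohomology
classes involved agree on the page. This hypothesis cannot be dropped: in every
odd dimension at least five there are two weakly fillable open books with the
same Weinstein page whose concatenation is overtwisted. Hence neither the weakly
fillable nor the tight monodromies form a monoid. We also show that Legendrian
surgery does not preserve tightness in the dimensions $4k+1\geq5$, and we obtain
tight contact manifolds with vanishing contact homology in all odd dimensions at
least five.
\end{abstract}
\maketitle

\section*{Introduction}

Fix a connected Liouville domain $(\Sigma,\omega=d\beta)$ of dimension $2n$, and
let $\Symp(\Sigma)$ be the group of its symplectomorphisms with support in the
interior. Every $\phi\in\Symp(\Sigma)$ is the monodromy of a contact open book
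$M_\phi=M_{(\Sigma,\phi)}$ of dimension $2n+1$. Klukas \cite[Theorem~1]{Kl} and
Avdek \cite{Av} independently found an exact symplectic cobordism from
$M_{\phi_0}\sqcup M_{\phi_1}$ to $M_{\phi_0\phi_1}$. The case $n=1$ goes back to
\cite{BEV,Ba}.

Our main result says that, for a weak cobordism (\S\ref{sec:cob}), the monodromy
at the positive end has to agree with $\phi_0\phi_1$ only after a small
deformation of $\omega$. Cohomology and homology have real coefficients unless
stated otherwise. Adapting a term of Seidel \cite{Se}, we call a
symplectomorphism \emph{$a$-fragile} if it becomes Hamiltonian isotopic to the
identity as soon as $\omega$ is deformed in the direction $a\in H^2(\Sigma)$; the
precise definition is in \S\ref{sec:concat}. Let $\Fr_a(\Sigma)$ be the group
generated by these maps.

\begin{thm}\label{thm:main}
Let $\phi_0,\phi_1\in\Symp(\Sigma)$, and let $c_i\in H^2(M_{\phi_i})$, $i=0,1$,
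restrict to the same class $a$ on the page. Then for every $\chi\in\Fr_a(\Sigma)$
there is a weak cobordism from $(M_{\phi_0},c_0)\sqcup(M_{\phi_1},c_1)$ to
$(M_{\phi_0\phi_1\chi},c)$, where $c$ restricts to $a$ on the page. In
particular, if each $M_{\phi_i}$ has a weak filling of class $c_i$, then
$M_{\phi_0\phi_1\chi}$ is weakly fillable.
\end{thm}

For $\chi=\id$ and $c_0=c_1=0$ the cobordism is the exact one of \cite{Kl,Av},
which our proof uses. For $\chi=\id$ the assertion about fillings is due to Avdek
\cite[\S1.5.1]{Av}, and this is the closest earlier result. The new feature is
the factor $\chi$. If $n=2$, then $\Fr_a(\Sigma)$ contains all even powers of the
Dehn twist in any Lagrangian sphere on which $a$ is non-zero. Examples for
$n\geq3$ are given in \S\ref{sec:concat}. Part (b) of the next theorem shows that
in the situation of Theorem~\ref{thm:main} there may be no exact or strong
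cobordism at all: take $\phi_0=\phi_1=\id$ and $\chi=\tau^{-2}$.

\begin{thm}\label{thm:twist}
Let $n\geq2$ be even and let $\tau$ be the right-handed Dehn twist of $D^*S^n$.
\begin{itemize}
\item[(a)] $M_{\tau^{2m}}$ is tight for every $m\in\Z$.
\item[(b)] For $n=2$, the manifold $M_{\tau^j}$ is weakly fillable if and only if
$j\geq0$ or $j$ is even. It is strongly fillable if and only if $j\geq0$.
\end{itemize}
\end{thm}

Avdek \cite{Av} had shown that $M_{\tau^j}$ has no exact filling for $j<0$; see
\cite{CDK} for related obstructions. Part (b) rests on Seidel's fragility of
$\tau^2$ in dimension four \cite{Se}. For $n\geq4$ we use a geometric counterpart
of Siegel's work \cite{Si} on squared Dehn twists and bulk deformations.

A Legendrian surgery turns $M_{\tau^{-2}}$ into $M_{\tau^{-1}}$, which is
overtwisted \cite{CMP}. So Wand's theorem \cite{Wa}, that Legendrian surgery
preserves tightness of closed $3$-manifolds, does not extend to higher dimensions.

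\begin{cor}\label{cor:wand}
In every dimension $4k+1\geq5$ there is a closed tight contact manifold on which
a single Legendrian surgery produces an overtwisted one.
\end{cor}

This is a contact analogue of the subflexible Weinstein domains of Murphy and
Siegel \cite{MS}, which are also built from squared Dehn twists.

For $n=1$ the weakly fillable monodromies form a monoid \cite{BEV,Ba}, and by
\cite{Co,Wa} so do the tight ones. For $n\geq2$ Avdek proved the first statement
when $H^2(\Sigma)=0$ and left the general case open \cite[\S1.5.1]{Av}. Our last
theorem shows that both statements fail for every $n\geq2$. It follows that the
hypothesis on $c_0$ and $c_1$ in Theorem~\ref{thm:main} cannot be omitted.

\begin{thm}\label{thm:monoid}
For every $n\geq2$ there are a Weinstein domain $\Sigma$ of dimension $2n$ and
$\phi_0,\phi_1\in\Symp(\Sigma)$ such that $M_{\phi_0}$ and $M_{\phi_1}$ are weakly
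fillable and tight, while $M_{\phi_0\phi_1}$ is overtwisted.
\end{thm}

The construction behind this theorem also gives the following.

\begin{cor}\label{cor:aot}
In every odd dimension at least five there is a closed, weakly fillable, tight
contact manifold that becomes overtwisted after a contact surgery along an
isotropic $2$-sphere. Its contact homology with untwisted rational coefficients
vanishes.
\end{cor}

Whether a tight manifold can have vanishing contact homology is a folklore
question, recorded in \cite[\S1]{Zh}. To our knowledge, closed examples were
known only in dimension three \cite{Av2,ALZ}. We do not decide whether tightness
is preserved by Legendrian surgery in the dimensions $4k+3\geq7$, or by connected
sums in dimensions at least five.

\section{Preliminaries}

\subsection{Symplectic cobordisms}\label{sec:cob}

Following \cite{MNW}, a $2$-form $\eta$ on a contact manifold
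$(M^{2n+1},\ker\alpha)$ is called \textbf{dominating} if
\[
\alpha\wedge(\eta+t\,d\alpha)^n>0\qquad\text{for all }t\geq0 .
\]
This is a pointwise condition, and it does not depend on the choice of $\alpha$.
A \textbf{weak filling of class} $c\in H^2(M)$ is a compact symplectic manifold
$(X,\Omega)$ with oriented boundary $M$ such that $\Omega|_{TM}$ is dominating and
represents $c$. Strong fillings are weak fillings of class $0$.

Let $M_\pm$ be closed contact manifolds and $c_\pm\in H^2(M_\pm)$. A compact
oriented manifold $W$ with $\partial W=(-M_-)\sqcup M_+$ is a \textbf{weak
cobordism} from $(M_-,c_-)$ to $(M_+,c_+)$ if there are a contact form $\alpha_-$
and a representative $\eta_-$ of $c_-$ with the following property. For every
sufficiently large $T$, the manifold $W$ carries a positive symplectic form that
restricts to $\eta_-+T\,d\alpha_-$ on $M_-$ and to a dominating representative of
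$c_+$ on $M_+$. For $M_-=\emptyset$ this is a weak filling. We ask for more than
domination at the negative end so that cobordisms can be composed. Part (b) below
is the collar argument of \cite{MNW}.

\begin{lem}\label{lem:glue}
{\rm(a)} If $(W,d\lambda)$ is an exact cobordism from $M_-$ to $M_+$ and
$c\in H^2(W)$, then $W$ is a weak cobordism from $(M_-,c|_{M_-})$ to
$(M_+,c|_{M_+})$.

{\rm(b)} The union of a weak cobordism from $(M_-,c_-)$ to $(M,c)$ and a weak
cobordism from $(M,c)$ to $(M_+,c_+)$ is a weak cobordism.
\end{lem}

\begin{proof}
For (a), use $\eta+T\,d\lambda$ with $[\eta]=c$ and $T$ large.

For (b), fix one of the symplectic forms on the lower cobordism, and let $\eta_0$
be its restriction to $M$. Let $\alpha,\eta$ be the data on $M$ that belong to the
upper cobordism, and write $\eta-\eta_0=d\gamma$. Choose
$\kappa\colon[0,T]\to[0,1]$ with $\kappa=0$ on $[0,T/2]$, $\kappa=1$ near $T$ and
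$|\kappa'|\leq4/T$. The closed form $\eta_0+d(t\alpha)+d(\kappa\gamma)$ on
$[0,T]\times M$ has top power
\begin{equation}\label{eq:collar}
(n+1)\,dt\wedge(\alpha+\kappa'\gamma)\wedge(\eta_0+t\,d\alpha+\kappa\,d\gamma)^n .
\end{equation}
For $t\leq T/2$ this is positive because $\eta_0$ is dominating. For $t\geq T/2$
it equals $(n+1)t^n\big(dt\wedge\alpha\wedge d\alpha^n+O(1/T)\big)$. So for large
$T$ we have a symplectic collar with boundary forms $\eta_0$ and
$\eta+T\,d\alpha$. A symplectic form is determined near a hypersurface by its
restriction, so the three pieces can be glued.
\end{proof}

\subsection{Open books}

We use the following facts. An explicit model of $M_\phi$ is given in
\S\ref{sec:concat}.

\begin{itemize}
\item[(O1)] Every closed connected contact manifold is of the form
$M_{(\Sigma,\phi)}$ with $\Sigma$ Weinstein \cite{Gx,HH}. A Weinstein page is
built on its boundary with handles of index $\geq n$, and the open book is then
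built on a thickened page with handles of index $\geq n+1$.

\item[(O2)] Let $n\geq2$. A Lagrangian sphere $L$ in a page can be made
Legendrian, and Legendrian surgery along it turns $M_\phi$ into $M_{\phi\tau_L}$.
Attaching a Weinstein handle to $\Sigma$, with $\phi$ extended by the identity,
amounts to contact surgery along the attaching sphere in the binding. In
particular, boundary connected sums of pages give contact connected sums. See
\cite{vK}.

\item[(O3)] There is an exact cobordism $W(\phi,\psi)$ from $M_\phi\sqcup M_\psi$
to $M_{\phi\psi}$, obtained by attaching a generalized $1$-handle along one page
of each component \cite{Kl,Av}. It is homotopy equivalent to
$M_\phi\cup_\Sigma M_\psi$, and a page of the positive end is homotopic to this
copy of $\Sigma$.
\end{itemize}

\subsection{Overtwistedness}

Overtwistedness is meant in the sense of \cite{BEM}, and \textbf{tight} means not
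overtwisted. On $\C$ we use the coordinates $\rho=\pi|z|^2$ and
$\theta=\arg(z)/2\pi\in\R/\Z$, so that $\rho\,d\theta$ is the standard Liouville
form. If $N$ has the contact form $\alpha$, we give $N\times\C$ the contact form
$\alpha+\rho\,d\theta$. In dimensions at least five the following is known.

\begin{itemize}
\item[(T1)] The open book $M_{(D^*S^n,\tau^{-1})}$ is overtwisted. If $N$ is
overtwisted, then so is $N\times\C$. Every overtwisted manifold contains, inside
an embedded ball, a plastikstufe with spherical core and trivial rotation
\cite{CMP}.

\item[(T2)] In the symplectization of a contact manifold that contains such a
plastikstufe in a ball, every formal Lagrangian embedding of a closed manifold is
isotopic to an exact Lagrangian embedding \cite[Theorem~1]{Mu2}.

\item[(T3)] An overtwisted manifold has no semipositive weak filling, by (T1) and
\cite[Theorem~F]{MNW}. In fact it has no weak filling at all \cite{SSZ}.
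\end{itemize}

Call a weak filling \textbf{good} if its first Chern class vanishes on $\pi_2$.
Good fillings and six-dimensional fillings are semipositive. Thus the polyfold
result \cite{SSZ} is not needed for any of our numbered statements. It only serves
to conclude that the overtwisted manifolds in Theorem~\ref{thm:monoid} are not
weakly fillable.

\section{Concatenation of open books and fragile symplectomorphisms}
\label{sec:concat}

Let $a\in H^2(\Sigma)$. We call $\chi\in\Symp(\Sigma)$ \textbf{$a$-fragile} if
there are a collar $C$ of $\partial\Sigma$ and smooth families of symplectic forms
$\omega_s$ and diffeomorphisms $\chi_s$, $s\in[0,\varepsilon)$, such that
\begin{itemize}
\item $\omega_0=\omega$, $\chi_0=\chi$ and $[\omega_s]=sa$;
\item for each $s>0$, the map $\chi_s$ is the time-one map, with respect to
$\omega_s$, of a time-dependent Hamiltonian that vanishes on $C$.
\end{itemize}
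No control on these Hamiltonians is required as $s\to0$. The inverse of an
$a$-fragile map is $a$-fragile. The identity is $a$-fragile for every $a$. Squared
Dehn twists are treated in \S\ref{sec:twist}.

\begin{ex*}
Let $n\geq3$, and let $L_0,L_1\subset\Sigma$ be Lagrangian spheres that meet
cleanly in a circle $\ell$. Two discs bounding $\ell$, one in each sphere, form a
class $A\in H_2(\Sigma)$. If $a(A)\neq0$, then the commutator
$[\tau_{L_0},\tau_{L_1}]$ is $a$-fragile.

Indeed, represent $a$ by a form $\eta$ that vanishes near $L_0$, and put
$\omega_s=\omega+s\eta$. Near $L_1$ write $\eta=d\zeta$. Since
$\int_\ell\zeta=\pm a(A)$, we may assume that $\zeta|_{T\ell}$ has no zeros. The
flow $j_s$ of the field $V_s$ defined by $\iota_{V_s}\omega_s=-\zeta$ satisfies
$j_s^*\omega_s=\omega$ near $L_1$. Along $\ell$ the field $V_0$ lies nowhere in
$(T\ell)^\omega=TL_0+TL_1$, so $j_s(L_1)$ is disjoint from $L_0$ for small $s>0$.
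Put $\chi_s=[\tau_{L_0},j_s\tau_{L_1}j_s^{-1}]$. Shrinking the supports of the two
twists gives a Hamiltonian isotopy from $\chi_s$ to the identity.
\end{ex*}

The main step towards Theorem~\ref{thm:main} is the following.

\begin{prop}\label{prop:fill}
If $\chi$ is $a$-fragile, then $M_\chi$ has a weak filling $X$ whose class
restricts to $a$ on the page. The inclusion of the page in $X$ is a homotopy
equivalence, and $c_1(X)=c_1(\Sigma)$.
\end{prop}

We first deduce the theorem from it.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By (O3) and the Mayer--Vietoris sequence, classes on $M_\phi$ and $M_\psi$ that
both restrict to $a$ extend over $W(\phi,\psi)$. The extension restricts to $a$ on
a page of the positive end. With Lemma~\ref{lem:glue}(a) this settles the case
$\chi=\id$.

Now let $\chi$ be $a$-fragile, and let $M_\phi$ carry a class that restricts to
$a$. The disjoint union of $[0,1]\times M_\phi$ and the filling from
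Proposition~\ref{prop:fill} is a weak cobordism from $M_\phi$ to
$M_\phi\sqcup M_\chi$. Composing it with $W(\phi,\chi)$ gives a weak cobordism from
$M_\phi$ to $M_{\phi\chi}$, and the class at the positive end again restricts to
$a$. Every element of $\Fr_a(\Sigma)$ is a product of $a$-fragile maps, so the
theorem follows from Lemma~\ref{lem:glue}(b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fill}]
\emph{Step 1: the contact form.}
Put $B=\partial\Sigma$. After shrinking the collar we have $C=(-r_0,0]\times B$ and
$\beta=e^r\beta_0$ on $C$. Choose $f\colon\Sigma\to[0,1]$ as follows. It equals $1$
outside a compact subset of $C$. On $C$ it is a non-increasing function of $r$ that
vanishes only at $r=0$, and $f'(0)<0$. Let $\mu\colon[0,1]\to[0,1]$ equal $0$ near
$0$ and $1$ near $1$.

On the mapping torus
$\Sigma(\chi)=(\Sigma\times[0,1])/\big((p,1)\sim(\chi(p),0)\big)$, with second
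coordinate $\theta$, we have the forms $\omega$ and
\[
\lambda=(1-\mu(\theta))\,\beta+\mu(\theta)\,\chi^*\beta .
\]
The manifold $M_\chi$ is obtained by collapsing the circles over the points of
$B$. Its part over $C$ is identified with the smooth hypersurface
$\{\rho=f(p)\}\subset C\times\C$. For large $K$ its contact structure is defined by
\[
\alpha_K=\lambda+Kf\,d\theta .
\]
This is the Thurston--Winkelnkemper--Giroux form. We need an estimate that is
uniform in $K$.

\begin{claim*}
There are $\delta,K_0>0$ with the following property. Let $\Theta$ be a $2$-form
at a point of $\Sigma(\chi)$ that is $\delta$-close to $\omega$. If the point lies
over $C$, assume that $\Theta$ is pulled back from $C$. Then for all $K\geq K_0$ the
form $\Theta+K\,d(f\,d\theta)$ is dominating for $\ker\alpha_K$ at the corresponding
point of $M_\chi$.
\end{claim*}

For $u\in[0,1]$ put $\Theta'=(1-u)\Theta+u\,d\lambda$. These forms are uniformly
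bounded, they are $\delta$-close to $\omega$ along the pages, and over $C$ they are
pulled back from $C$. It suffices to show that
$\alpha_K\wedge\big(\Theta'+K\,d(f\,d\theta)\big)^n$ is positive. This form equals
\[
\begin{array}{ll}
K\,d\theta\wedge(\Theta')^n+\lambda\wedge(\Theta')^n
 &\text{over }\Sigma\setminus C,\\[3pt]
K\,d\theta\wedge\big(f\,(\Theta')^n-nf'\,dr\wedge\beta\wedge(\Theta')^{n-1}\big)
 &\text{over }C\setminus B,\\[3pt]
nK\,\beta_0\wedge(\Theta')^{n-1}\wedge d\rho\wedge d\theta
 &\text{along the binding.}
\end{array}
\]
On $C$ we have $n\,dr\wedge\beta\wedge\omega^{n-1}=\omega^n$. So for small $\delta$
the last two expressions are positive for all $K>0$, and the first is positive for
all $K$ beyond some $K_0$. This proves the Claim.

\smallskip
\emph{Step 2: the boundary form.}
Define $G_s\colon\Sigma\times[0,1]\to\Sigma$ and a closed form $\Theta_s$ by
\[
G_s(p,\theta)=\chi_{s\mu(\theta)}^{-1}\big(\chi_0(p)\big),
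\qquad\Theta_s=G_s^*\omega_s .
\]
This form equals $\omega_s$ near $\theta=0$. Since $\chi_s$ preserves $\omega_s$, it
equals $\chi_0^*\omega_s$ near $\theta=1$. Hence it descends to $\Sigma(\chi)$. Over
$C$ it equals $\omega_s$, and $\Theta_s\to\omega$ as $s\to0$. Fix $s>0$ so small that
the Claim applies to $\Theta_s$ at every point.

\smallskip
\emph{Step 3: the filling.}
Let $\psi_\theta$ be a Hamiltonian isotopy of $(\Sigma,\omega_s)$ that equals $\id$
near $\theta=0$ and $\chi_s$ near $\theta=1$. Its generating field $V_\theta$
satisfies $\iota_{V_\theta}\omega_s=dH_\theta$, where we may take $H$ to vanish on $C$
and for $\theta$ near $0$ and $1$. The map $(p,\theta)\mapsto(\psi_\theta(p),\theta)$
pulls $\omega_s+dH\wedge d\theta$ back to $\omega_s$. Therefore
\[
\Psi\colon\Sigma(\chi)\to\Sigma\times\R/\Z,\qquad
\Psi(p,\theta)=\big(\psi_\theta(G_s(p,\theta)),\theta\big),
\]
is a diffeomorphism, equal to the identity over $C$, with
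$\Psi^*(\omega_s+dH\wedge d\theta)=\Theta_s$. Put
\[
X=\{(p,z)\in\Sigma\times\C:\ \rho\leq f(p)\},\qquad
\Omega=\omega_s+d\big((K\rho+\mu(\rho)H)\,d\theta\big).
\]
Then
\[
\Omega^{n+1}=(n+1)\big(K+\mu'(\rho)H\big)\,\omega_s^n\wedge d\rho\wedge d\theta .
\]
Only now do we choose $K$, subject to $K\geq K_0$ and $K>\max|\mu'|\cdot\max|H|$.
Then $\Omega$ is symplectic. The map $\Psi$ identifies $M_\chi$ with $\partial X$. On
$\partial X$ we have $\rho=1$ wherever $H\neq0$, so $\Omega$ restricts to
$\Theta_s+K\,d(f\,d\theta)$. This form is dominating by the Claim, and it restricts to
$\omega_s$ on the page $\theta=0$. Thus $(X,\Omega/s)$ is the required filling. The
last assertion holds because $X$ retracts to $\Sigma\times\{0\}$, near which $\Omega$
is a product.
\end{proof}

\section{Fillings and squared Dehn twists}\label{sec:twist}

Let $n=2k$, and let
\[
\Sigma=D^*S^n=\{(q,p)\in\R^{n+1}\times\R^{n+1}:\ |q|=1,\ p\perp q,\ |p|\leq3\epsilon\}.
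\]
Identify $\mathfrak{so}(n+1)$ with its dual by
$\langle A,A'\rangle=\frac12\operatorname{tr}(A^TA')$. The \textbf{twistor space} $P$
consists of the pairs $(q,I)$, where $q\in S^n$, the matrix $I\in\mathfrak{so}(n+1)$
kills $q$, and $I$ restricts to a positively oriented complex structure on $q^\perp$.
Since $I$ determines $q$, the space $P$ is an adjoint orbit. Let $\eta$ be its
invariant symplectic form with moment map $I$. The fibres of $P\to S^n$ are copies of
the adjoint orbit $F=SO(2k)/U(k)$, and $\eta$ restricts to its homogeneous K\"ahler
form.

Let $\pr\colon E\to\Sigma$ be the pull-back of $P$ to $\Sigma$. The form
\[
\omega_s=\pr^*\omega+s\eta
\]
on $E$ is symplectic for small $s\neq0$. For $k=1$ we have $E=\Sigma$, the form $\eta$
is the pull-back of an area form on $S^2$, and the next lemma and its proof are
Seidel's \cite{Se}.

\begin{lem}\label{lem:twistor}
There is a smooth family $\chi_s$ of diffeomorphisms of $E$, for $|s|$ small, with the
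following properties. The map $\chi_0$ is a bundle map covering $\tau^2$. For $s\neq0$
the map $\chi_s$ is generated, with respect to $\omega_s$, by a Hamiltonian supported
in $\{|p|\leq2\epsilon\}$.
\end{lem}

\begin{proof}
The action of $SO(n+1)$ on $(E,\omega_s)$ has the moment map
\[
\Phi_s=pq^T-qp^T+sI,\qquad|\Phi_s|^2=|p|^2+ks^2 .
\]
Let $s\neq0$ and $h_s=\sqrt{|p|^2+s^2}$. This function is smooth and invariant, and
$dh_s=\langle\Phi_s,d\Phi_s\rangle/h_s$. So its Hamiltonian flow is
$x\mapsto\exp\big(t\,\Phi_s(x)/h_s(x)\big)\cdot x$.

This flow is $2\pi$-periodic. By continuity it suffices to check this at points
$x=(q,p,I)$ with $p\neq0$. The three-dimensional space $V$ spanned by $q,p,Ip$ is
invariant under $I$ and $\Phi_s(x)$. On $V$ the skew map $\Phi_s(x)$ has norm $h_s(x)$,
and on $V^\perp$ it equals $sI$. Hence $\exp(2\pi\Phi_s(x)/h_s(x))$ is the identity on
$V$ and commutes with $I$. It therefore fixes $x$.

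Choose a function $g$ with $g'=1$ on $[0,\epsilon]$ and $g=0$ on $[2\epsilon,\infty)$.
The time-$2\pi$ map of $g(h_s)$ is
\[
\chi_s(x)=\exp\big(2\pi g'(h_s(x))\,\Phi_s(x)/h_s(x)\big)\cdot x .
\]
It is the identity where $h_s\leq\epsilon$, so the family extends smoothly to $s=0$.
The map $\chi_0$ covers the normalized geodesic flow for the time $2\pi g'(|p|)$, which
is $\tau^{\pm2}$. Replace $\chi_s$ by its inverse if necessary.
\end{proof}

Now let $L$ be a Lagrangian sphere in any four-dimensional page, and let $a(L)\neq0$.
Then $a$ has a representative that equals a non-zero constant multiple of $\eta$ on a
Weinstein neighbourhood of $L$. By the lemma, all even powers of $\tau_L$ are
$a$-fragile. Since $L\cdot L=-2$, a generic class $a$ is non-zero on any given finite
set of Lagrangian spheres. Theorem~\ref{thm:main} thus shows that \emph{every
five-dimensional open book whose monodromy is a product of even powers of Dehn twists,
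of arbitrary signs, is weakly fillable.}

\begin{proof}[Proof of Theorem~\ref{thm:twist} for $n=2$]
For even $j$, Proposition~\ref{prop:fill} gives a good weak filling of $M_{\tau^j}$,
whose class is non-zero on the zero section. So $M_{\tau^j}$ is tight by (T3). For
$j\geq0$ there is a Weinstein filling by (O2).

For $j<0$, (O2) gives an exact cobordism from $M_{\tau^j}$ to $M_{\tau^{-1}}$. By
Lemma~\ref{lem:glue}, (T1) and (T3), the manifold $M_{\tau^j}$ has no weak filling of
class $0$, and in particular no strong filling. If $j$ is odd, then $\tau^j$ acts by
$-1$ on $H_2(\Sigma)$. This group surjects onto $H_2(M_{\tau^j})$ by (O1), so
$H^2(M_{\tau^j})=0$. Hence there is no weak filling for odd $j<0$.
\end{proof}

For $n\geq4$ we fill an $F$-bundle over the open book instead of the open book itself.
Suppose that a $2$-form $\Theta$ on the total space of a fibre bundle is non-degenerate
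on the fibres. The $\Theta$-orthogonal complement of the fibre at $x$ projects
isomorphically to the tangent space of the base. We write $\Theta^\red_x$ for the form
induced on that tangent space. Then $\Theta$ is non-degenerate at $x$ if and only if
$\Theta^\red_x$ is. Adding to $\Theta_x$ the pull-back of a form on the base adds that
form to $\Theta_x^\red$.

\begin{proof}[Proof of Theorem~\ref{thm:twist} for $n\geq4$]
Put $M=M_{\tau^{2m}}$.

\smallskip
\emph{Step 1: a filling of a bundle over $M$.}
Carry out Steps 2 and 3 of the proof of Proposition~\ref{prop:fill} with $E$,
$\chi_s^m$ and $f\circ\pr$ in place of $\Sigma$, $\chi_s$ and $f$. For every small $s>0$
and every large $K$, depending on $s$, this gives a compact symplectic manifold
$(X,\Omega)$ that is homotopy equivalent to $E$. Its boundary $\widetilde M$ is the open
book with page $E$ and monodromy $\chi_0^m$, so it is an $F$-bundle over $M$. The
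restriction of $\Omega$ to the boundary is
\[
\widetilde\Omega=\Theta_s+K\,d(f\,d\theta),\qquad
\Theta_s=(\pr\circ G_s)^*\omega+s\,G_s^*\eta .
\]
Since $G_0$ is the projection to $E$, we can write $\Theta_s=\pr^*\omega+s\,\Xi_s$ with
$\Xi_s$ smooth in $s$. On vectors tangent to the fibres, $d(\pr\circ G_s)$ is $O(s)$, so
$(\pr\circ G_s)^*\omega$ is $O(s^2)$ on the fibres. Hence $\Xi_0$ agrees with $\eta$ on
the fibres. For small $s>0$, therefore, $\Theta_s$ is non-degenerate on the fibres, and
\[
(\Theta_s)^\red_x=\omega+s\,(\Xi_s)^\red_x=\omega+O(s)
\]
uniformly in $x$. Over $C$ these reduced forms are pulled back from $C$. Fix $s$ so small
that the Claim applies to all of them, and then fix $K\geq K_0$. With $\alpha=\alpha_K$,
every form $\widetilde\Omega^\red_x$ is dominating for $\ker\alpha$. By parallel
transport all fibres are symplectomorphic to $(F,\omega_F)$, where $\omega_F=s\eta|_F$.

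\smallskip
\emph{Step 2: a completion with a product region.}
Suppose that $M$ is overtwisted. Let $U\subset M$ be an open ball containing a
plastikstufe as in (T1), with closure in the interior of a closed ball $U'$. Radial
parallel transport for the $\widetilde\Omega$-orthogonal connection identifies
$\widetilde M|_{U'}$ with $U'\times F$. In this trivialization the radial vector field is
$\widetilde\Omega$-orthogonal to the fibres. The homotopy formula for the radial
contraction thus gives $\widetilde\Omega=\omega_F-d\gamma$ over $U'$, with a $1$-form
$\gamma$ that vanishes on the fibres. Multiply $\gamma$ by a cut-off function on $M$ that
equals $1$ on $U$. Now $\gamma$ is defined on all of $\widetilde M$, it still vanishes on
the fibres, and $\widetilde\Omega+d\gamma=\omega_F$ over $U$.

Take $\kappa$ as in Lemma~\ref{lem:glue}, extended by $1$ for $t\geq T$, and consider
\[
\widetilde\Omega+d(t\alpha)+d(\kappa\gamma)\qquad\text{on }[0,\infty)\times\widetilde M .
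\]
This form agrees with $\widetilde\Omega$ on the fibres. Its reduced forms are
\[
dt\wedge(\alpha+\kappa'\gamma_x)+t\,d\alpha+(\widetilde\Omega+\kappa\,d\gamma)^\red_x .
\]
The last term is uniformly bounded, and it is dominating for $t\leq T/2$. As in
\eqref{eq:collar}, the form is symplectic for large $T$. Attaching this end to $X$ gives a
symplectic manifold $\widehat X$ that contains the product
\begin{equation}\label{eq:product}
\big((T,\infty)\times U,\ d(t\alpha)\big)\times(F,\omega_F).
\end{equation}

The manifold $\widehat X$ is tame, that is, geometrically bounded. Indeed, for $t\geq T$
the connection does not depend on $t$. On the fibres take a compatible almost complex
structure that is independent of $t$. On the horizontal spaces take the lift of a
dilation-invariant compatible structure on the symplectization of $M$. For large $t$ their
sum is uniformly tamed with respect to the sum of the fibre metric and the cone metric,
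and this metric is complete with bounded geometry.

The manifold $\widehat X$ is also monotone. It is homotopy equivalent to $P$, and
$\pi_2(P)=\pi_2(F)=\Z$ because $n\geq4$. By \eqref{eq:product}, its symplectic class and
first Chern class restrict to those of the Fano manifold $F$.

\smallskip
\emph{Step 3: a displaceable Lagrangian.}
The simply connected manifold $L_0=S^3\times S^{n-2}$ has a totally real embedding in
$\C^{n+1}$. To see this, let $e\colon S^3\to\C^3$ be a totally real embedding \cite{AR} and
$w\colon S^{n-2}\to\C^{n-2}$ the Whitney immersion. The map
$(x,y)\mapsto(e(x)+v(y),w(y))$ is a totally real immersion for any
$v\colon S^{n-2}\to\C^3$. It is injective if $v$ takes distant values at the two preimages
of the double point of $w$. So $L_0$ has a formal Lagrangian embedding in a Darboux ball.
By (T2) it has an exact Lagrangian embedding in $((0,\infty)\times U,d(t\alpha))$.

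The dilation $t\mapsto\nu t$ multiplies the symplectic form by $\nu$. Hence, for every $R$,
the set $(T,\infty)\times U$ contains a symplectic copy of the disc bundle $D_R^*L_0$ of
radius $R$, with exact zero section. Further dilation moves this zero section off itself
through exact Lagrangians. It is therefore displaced by a compactly supported Hamiltonian
isotopy of $(T,\infty)\times U$, as remarked in \cite{Mu2}. Let $\overline F=(F,-\omega_F)$,
and let $\Delta\subset F\times\overline F$ be the diagonal. Then
\[
L=L_0\times\Delta\ \subset\ D^*_RL_0\times F\times\overline F\ \subset\
\widehat X\times\overline F
\]
is a displaceable Lagrangian. It is simply connected, and hence monotone with minimal
Maslov number at least $2$. So its Floer homology over $\Z_2$ is defined and vanishes.

\smallskip
\emph{Step 4: the contradiction.}
By \cite{BC}, the Floer homology of such a Lagrangian in a tame manifold is computed by the
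pearl complex. This complex depends only on Morse data on $L$ and on the $J$-holomorphic
discs with boundary on $L$ of Maslov index at most $\dim L+1$, for generic $J$. By
monotonicity, the areas of these discs are bounded by a constant $A$ that depends only on
$n$ and $(F,\omega_F)$.

Fix a generic, geometrically bounded $J$ on $T^*L_0\times F\times\overline F$. By the
monotonicity lemma for holomorphic curves, there is an $R$ such that every connected
$J$-curve running from $L$ to the boundary of $D_R^*L_0\times F\times\overline F$ has area
greater than $A$. Use this $R$ in Step 3, and extend $J$ from
$D_R^*L_0\times F\times\overline F$ to $\widehat X\times\overline F$. The relevant discs in
the two ambient manifolds are then the same, and so are the pearl complexes. But in
$T^*L_0\times F\times\overline F$, Floer's computations for the zero section and for the
diagonal, together with the K\"unneth formula, give
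\[
HF(L,L)\cong H_*(L_0;\Z_2)\otimes H_*(F;\Z_2)\neq0 .
\]
This contradicts Step 3. Hence $M$ is tight.
\end{proof}

Corollary~\ref{cor:wand} now follows from (O2) and (T1).

\section{Overtwisted concatenations in all dimensions}\label{sec:all}

For $n=2$, Theorem~\ref{thm:monoid} is already proved: take $\Sigma=D^*S^2$,
$\phi_0=\tau^{-2}$ and $\phi_1=\tau$. To raise the dimension we need two lemmas. The first
combines Bourgeois's construction \cite{Bo} with the branched covers of Niederkr\"uger and
Presas \cite{NP}. It is essentially contained in \cite{NP,MNW,Gi}, and we prove the form
that we use. Write $D_R=\{\rho<R\}\subset\C$.

\begin{lem}\label{lem:large}
Let $(N,\xi=\ker\alpha)$ be a closed connected contact manifold with a good weak filling
$(X,\Omega)$, and let $R>0$. There are a closed surface $Q$ and a contact structure on
$N\times Q$ that has a good weak filling and contains $N\times D_R$ as a neighbourhood of a
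fibre.
\end{lem}

\begin{proof}
Call a contact structure $\ker\lambda$ on the product of $N$ with a surface \emph{fibred} if
it meets every fibre in $\xi$. The $d\lambda$-orthogonal complement $\mathcal H$ of $\xi$ in
$\ker\lambda$ is then a connection whose parallel transport preserves $\xi$. We orient the
surface by $d\lambda|_{\mathcal H}$. By \cite{Bo} there is a fibred contact structure on
$N\times T^2$.

Choose a coordinate disc in $T^2$. Let $\Pi_z\colon N\to N$ be the parallel transport along
the ray from $0$ to $z$, and let $b$ be a cut-off function on the disc, equal to $1$ near
$0$. Pull the contact structure back by $(x,z)\mapsto(\Pi_{b(z)z}(x),z)$. It remains fibred,
and near $z=0$ it now contains the radial vector field. So near $z=0$ it is defined by
$\alpha+u\,d\theta$, where $u/\rho$ is smooth and positive. For such forms the contact
condition is $\partial_\rho u>0$.

Choose a constant $c$ with $0<c<u/\rho$ near $z=0$, and a non-increasing cut-off function
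$b_1(\rho)$ with small support, equal to $1$ on $[0,\rho_0]$. Replace $u$ by
$(1-b_1)u+b_1c\rho$. The $\rho$-derivative of this function is
\[
(1-b_1)\,\partial_\rho u+b_1c+b_1'\,(c\rho-u)>0 .
\]
The new contact form is $\alpha+c\rho\,d\theta$ on $\{\rho<\rho_0\}$.

Make this modification at two points of $T^2$. Let $Q\to T^2$ be an $l$-fold cyclic cover,
totally branched over these points, with local model $(\rho,\theta)\mapsto(\rho,l\theta)$.
Near the branch points the contact form pulls back to $\alpha+lc\rho\,d\theta$. We obtain a
fibred contact structure $\ker\lambda$ on $N\times Q$ that contains $N\times D_{lc\rho_0}$.
Take $l$ so large that $lc\rho_0\geq R$.

Let $\sigma$ be an area form on $Q$, and give $X\times Q$ the form $\Omega+K\sigma$. Write
$\Omega+K\sigma+t\,d\lambda$ as a block matrix on $\xi\oplus\mathcal H$. The $\xi$-block is
$(\Omega+t\,d\lambda)|_\xi$. It is symplectic and positive, and its inverse is bounded
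uniformly in $t\geq0$. The mixed block depends on neither $t$ nor $K$. The Schur complement
on $\mathcal H$ is therefore $K\sigma+t\,d\lambda|_{\mathcal H}+O(1)$, which is positive for
all $t\geq0$ once $K$ is large. So $X\times Q$ is a weak filling. It is good because
$\pi_2(Q)=0$.
\end{proof}

Let $S$ be a \textbf{framed} isotropic sphere, that is, one with trivialized conformal
symplectic normal bundle, in a contact manifold $N$ that need not be closed. The completed
surgery cobordism $\widehat W(N,S)$ consists of the symplectization of $N$ and a
flow-invariant neighbourhood of the origin in the linear model of the Weinstein handle. The
two are glued along the Liouville trajectories through a neighbourhood of $S$. The surgered
manifold $N_S$ is the space of trajectories outside the stable manifold of the origin. If
$V\subset N$ is an open set containing $S$, then $V_S$ is open in $N_S$, and an exhaustion
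of $N$ gives an exhaustion of $N_S$.

\begin{lem}\label{lem:surgery}
If $N$ is closed, then $(N\times\C)_{S\times\{0\}}$ contains $N_S\times\C$ as an open subset.
\end{lem}

\begin{proof}
The symplectization of $N\times\C$ is the product of the symplectization of $N$ with
$(\C,\rho\,d\theta)$. The linear models of the two handles are related in the same way. Hence
\[
\widehat W(N\times\C,S\times\{0\})=\widehat W(N,S)\times\C .
\]
Realize $N_S$ as the upper boundary of the compact surgery cobordism in $\widehat W(N,S)$. The
hypersurface $N_S\times\C$ is transverse to the Liouville field of the product, misses the
stable manifold, and meets each trajectory at most once.
\end{proof}

\begin{prop}\label{prop:split}
For every $n\geq2$ there are closed connected contact manifolds $N_0,N_1$ of dimension $2n+1$
with good weak fillings, and a framed isotropic $2$-sphere $S\subset N_0\#N_1$, such that
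\begin{itemize}
\item[(i)] $(N_0\#N_1)_S$ is overtwisted;
\item[(ii)] both components of $[S]=(A_0,A_1)\in H_2(N_0)\oplus H_2(N_1)$ are non-zero.
\end{itemize}
\end{prop}

\begin{proof}
We use Murphy's $h$-principle \cite{Mu}, \cite[Chapter~7]{CE}. In dimensions at least five,
every formal Legendrian embedding is formally isotopic to a $C^0$-close loose Legendrian, and
formally isotopic loose Legendrians are Legendrian isotopic.

Let $n=2$. Put $N_0=M_{(D^*S^2,\tau^{-2})}$, and let $\Lambda\subset N_0$ be the Legendrian
zero section of a page. By \S\ref{sec:twist}, the manifold $N_0$ has a good weak filling,
$[\Lambda]\neq0$, and $(N_0)_\Lambda$ is overtwisted. In a Darboux ball $U$, choose a small
$3$-disc that meets $\Lambda$ once, transversely. Its boundary is smoothly isotopic in $U$ to
the Legendrian unknot, so it is a formal Legendrian. It is therefore isotopic in
$U\setminus\Lambda$ to a Legendrian sphere $\Lambda'$ that is loose in $U\setminus\Lambda$.

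We have $(N_0)_{\Lambda'}=N_0\#N_1$, where $N_1$ is the result of surgery along $\Lambda'$ in
the standard $S^5$. The Weinstein filling of $N_1$ is homotopy equivalent to $S^3$, so it is
good. Let $S$ be the sphere $\Lambda$, viewed in $N_0\#N_1$. Then $A_0=[\Lambda]\neq0$. Since
$\Lambda'$ is smoothly unknotted and $\pi_2(SO(3))=0$, the spanning disc of $\Lambda'$ closes
up to a $3$-sphere in the summand $N_1$. This sphere meets $S$ once, so $A_1\neq0$.

The manifold $(N_0\#N_1)_S$ is obtained from the overtwisted manifold $(N_0)_\Lambda$ by
surgery along the loose sphere $\Lambda'$. This sphere can be moved smoothly off a ball that
contains an overtwisted disc. By the $h$-principle it can be moved off that ball by a
Legendrian isotopy. This proves (i).

Now assume the statement for $n$. Put $N=N_0\sqcup N_1$ and $N_+=(N_0\#N_1)_S$. Thus $N_+$
arises from $N$ by surgeries along a $0$-sphere and a $2$-sphere. By Lemma~\ref{lem:surgery},
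applied twice, the same two surgeries on $N\times\C$ give a manifold that contains
$N_+\times\C$. It is overtwisted by (T1). An overtwisted disc is compact, so for some $R$ these
surgeries already make $N\times D_R$ overtwisted.

Lemma~\ref{lem:large} embeds $N_i\times D_R$ in a closed manifold $N_i'=N_i\times Q_i$ with a
good weak filling. The sphere $S\subset N_0'\#N_1'$ satisfies (i). The splitting in (ii) is
induced by the inclusion in the $1$-handle cobordism, and the cobordism for $N_0,N_1$ lies
inside the one for $N_0',N_1'$. So the components of $[S]$ are the images of $A_0,A_1$ under
the injective maps $H_2(N_i)\to H_2(N_i\times Q_i)$. This gives (ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:aot}]
By Lemma~\ref{lem:glue}, applied to a $1$-handle, $N_0\#N_1$ has a good weak filling. So it is
tight by (T3). The surgery cobordism induces a unital algebra map from the contact homology of
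$(N_0\#N_1)_S$ to that of $N_0\#N_1$ \cite{Pa}. The first algebra is zero \cite{BvK,CMP}, and
hence so is the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monoid}]
We may assume $n\geq3$. Take $N_0,N_1,S$ from Proposition~\ref{prop:split}, and write
$N_i=M_{(\Sigma_i,\phi_i)}$ with Weinstein pages. Put $\Sigma'=\Sigma_0\natural\Sigma_1$, and
extend $\phi_0$ and $\phi_1$ by the identity. Then $M'=M_{(\Sigma',\phi_0\phi_1)}$ is
$N_0\#N_1$. Let $B=\partial\Sigma'$ be its binding.

We first move $S$ into $B$, using the $h$-principle for isotropic immersions
\cite[Chapter~7]{CE}. By (O1), the map $\pi_2(B)\to\pi_2(M')$ is onto, so $S$ is homotopic to a
map into $B$. The bundle $TS^2\otimes\C$ is trivial and $S$ is framed, so the first Chern class
of $M'$ vanishes on $S$. As $B$ has trivial normal bundle, the contact structure of $B$ is
trivial along our map, of rank $n-1\geq2$. The map is therefore homotopic in $B$ to an isotropic
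immersion with trivial conformal symplectic normal bundle. Since $\dim B\geq5$, a generic such
immersion is an embedding. Call it $S'$.

The Stiefel manifold of complex $2$-frames in $\C^n$ is $2$-connected. So $S$ and $S'$ are
homotopic through isotropic immersions in $M'$. Since $\dim M'\geq7$, a generic such homotopy is
an isotopy. Framings are unique up to homotopy because $\pi_2(U(n-2))=0$. Hence $M'_{S'}$ is
contactomorphic to $M'_S$.

Let $\Sigma$ be obtained from $\Sigma'$ by attaching a Weinstein $3$-handle along $S'$, and
extend $\phi_0$ and $\phi_1$ by the identity once more. By (O2),
$M_{(\Sigma,\phi_0\phi_1)}=M'_{S'}$, which is overtwisted.

It remains to fill $M_{(\Sigma,\phi_0)}$; the argument for $\phi_1$ is symmetric. Write
$[S']=(A_0',A_1')\in H_2(\Sigma_0)\oplus H_2(\Sigma_1)$. The class $A_i'$ maps to $A_i$, so
$A_1'\neq0$. By (O2),
\[
M_{(\Sigma,\phi_0)}=\big(N_0\,\#\,M_{(\Sigma_1,\id)}\big)_{S'} .
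\]
Let $X_0$ be a good weak filling of $N_0$, of class $c_0$. Choose $a\in H^2(\Sigma_1)$ with
\[
a(A_1')=-c_0(A_0).
\]
Proposition~\ref{prop:fill} gives a weak filling $X_1$ of $M_{(\Sigma_1,\id)}$ whose class
restricts to $a$. It is good, because $c_1(\Sigma_1)$ is the restriction of the first Chern class
of a good filling of $N_1$. By the choice of $a$, the sum of the two filling classes vanishes on
$S'$. So they extend over the exact cobordism formed by the $1$-handle and the $3$-handle.

Lemma~\ref{lem:glue} now gives a weak filling of $M_{(\Sigma,\phi_0)}$. Up to homotopy it is
$X_0\vee X_1$ with a $3$-cell attached. Its spherical homology classes of degree two are sums of
spherical classes of $X_0$ and $X_1$, so it is good. By (T3), $M_{(\Sigma,\phi_0)}$ is tight.
\end{proof}

\end{document}
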